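\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\df}{\overset{\mathrm{def}}{=}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title{The Davenport--Lewis problem for representations of forms by forms}
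\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be an irrational positive definite quadratic form in $n\geq4m+1$ variables. We prove that $Q$ represents, with an arbitrarily small error in each coefficient, every reduced real positive definite form in $m$ variables whose minimum is large enough. There is no Diophantine condition on $Q$ and no restriction on the shape of the represented form. This is the counterpart for irrational forms of the theorem of Hsia, Kitaoka and Kneser. For $m=1$ it is the conjecture of Davenport and Lewis, proved by G\"otze.

The representations can be given prescribed residues and prescribed approximate directions, and their number is at least of the expected order.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Davenport--Lewis type problems}

Let $Q$ be a real positive definite $n\times n$ matrix, and write $Q[X]\df X^{t}QX$. We call $Q$ \emph{irrational} if it is not proportional to an integral matrix. Davenport and Lewis \cite{DL} conjectured that, for irrational $Q$ and $n\geq5$, the gaps between consecutive elements of $Q[\Z^{n}]$ tend to zero. This is the definite counterpart of the Oppenheim conjecture. It needs different tools, because the orthogonal group of $Q$ is compact. The conjecture was proved by Bentkus and G\"otze \cite{BG} for $n\geq9$ and by G\"otze \cite{Go} for $n\geq5$. A proof based on averages over $\mathrm{SL}_{2}(\R)$-orbits of lattices is due to Buterus, G\"otze, Hille and Margulis \cite{BGHM}.

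\subsubsection{The problem for Gram matrices}

For indefinite irrational forms, density is known for the Gram matrices of tuples of integral vectors, and not only for single values. See Dani and Margulis \cite{DM}, Borel and Prasad \cite{BP}, and the quantitative results of Gorodnik and Weiss \cite{GW}. We study the corresponding question for definite forms:
\begin{quote}
\emph{If $n$ is large in terms of $m$, is every reduced real positive definite $m\times m$ matrix $T$ of large minimum close to $Q[X]$ for some $X\in M_{n\times m}(\Z)$?}
\end{quote}
Here ``reduced'' means reduced in the sense of Minkowski. Every positive definite matrix is $\mathrm{GL}_{m}(\Z)$-equivalent to a reduced one, and the minimum of a reduced matrix $T$ on $\Z^{m}\smallsetminus\{0\}$ is $T_{11}$.

\subsection{On the work of Hsia, Kitaoka and Kneser}

For integral forms the analogous question is classical. Hsia, Kitaoka and Kneser \cite{HKK} proved that, when $n\geq2m+3$, an integral $Q$ represents every integral $T$ of large minimum that it represents locally. Under primitivity and further local conditions, Ellenberg and Venkatesh \cite{EV} reached bounded codimension by using $p$-adic unipotent flows. For primitive representations the range $n\geq m+3$ is due to Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}.

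In these theorems the successive minima of $T$ may have completely unrelated sizes. The proofs use the $p$-adic orthogonal groups of $Q$, and an irrational form has no such groups.

\subsubsection{Earlier analytic results}

The equation $Q[X]=T$ is a system of $r=m(m+1)/2$ quadratic equations. Irrational systems were treated by M\"uller \cite{Mu1,Mu2}, assuming that all forms in the real pencil are irrational and have rank greater than $8r$. In our situation this requires $n>4m(m+1)$, and the variables must range over boxes of comparable sizes. For integral systems, Kim and Yeon \cite{KY} recently reached the threshold of $4r+1$ variables. A bound of this kind is still quadratic in $m$.

Unequal sizes are a known obstacle even when $Q$ is integral. Raghavan's asymptotic formula \cite{Ra} assumes $T_{11}\gg(\det T)^{1/m}$. In the circle method treatments of Dietmann and Harvey \cite{DH} and of Brandes \cite{Br}, the number of variables grows with $\log T_{mm}/\log T_{11}$. To our knowledge, the question above had not been answered for any $m\geq2$, in any number of variables.

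\subsubsection{An HKK type result for irrational forms}

The next two statements are special cases of our main result, Theorem \ref{thm:main}. We write $\|\cdot\|$ for the largest absolute value of an entry.

\begin{thm}\label{thm:intro}
Let $n\geq4m+1$ and let $Q$ be an irrational positive definite $n\times n$ matrix. For every $\varepsilon>0$ there is $C>0$ with the following property. For every reduced real positive definite $m\times m$ matrix $T$ with $T_{11}\geq C$, there is $X\in M_{n\times m}(\Z)$ such that
\[
\|Q[X]-T\|<\varepsilon.
\]
\end{thm}

For example, given any real numbers $t_{1},\dots,t_{m}\geq C$, there are integral vectors $x_{i}$ with $|Q[x_{i}]-t_{i}|<\varepsilon$ and $|x_{i}^{t}Qx_{j}|<\varepsilon$ for $i\neq j$. We can also impose congruences and bound the number of solutions from below.

\begin{thm}\label{thm:intro-cong}
Let $n,m,Q$ be as above, let $q\in\N$ and let $X_{0}\in M_{n\times m}(\Z)$. For every $\varepsilon>0$ there are $c,C>0$ such that, for all reduced $T$ with $T_{11}\geq C$,
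\[
\#\left\{X\in X_{0}+qM_{n\times m}(\Z)\ \middle|\ \|Q[X]-T\|<\varepsilon\right\}\geq c\,(\det T)^{(n-m-1)/2}.
\]
\end{thm}

\begin{rem*}
We do not claim that $4m+1$ is optimal. The condition $n\geq m+2$ is necessary. Indeed, the reduced matrices with diagonal entries in $[P^{2},2P^{2}]$ fill a volume $\asymp P^{m(m+1)}$. Only $O(P^{mn})$ matrices $X$ are available to approximate them, and each covers a volume $O(\varepsilon^{m(m+1)/2})$.
\end{rem*}

\subsection{Structure of the paper}

We choose the columns of $X$ one at a time, starting with the shortest. The columns already chosen confine the next one to a very thin slab. The lattice points in this slab play the role of an orthogonal lattice. The main point is that, for most choices of a column, the new slab has no more resonances than the circle method can tolerate.

\begin{itemize}
\item Section \ref{sec:conv} fixes notation and collects facts from the geometry of numbers.
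\item Section \ref{sec:main} states Theorem \ref{thm:main} and derives Theorems \ref{thm:intro} and \ref{thm:intro-cong} from it.
\item The remaining sections prove Theorem \ref{thm:main}.
\begin{itemize}
\item Section \ref{sec:slabs} measures the resonances of a slab and defines regular sequences of slabs.
\item Section \ref{sec:scale} shows that regularity survives an arbitrary increase of the radius. This is what allows all shapes of $T$. It uses an estimate in the style of \cite{EMM,BGHM}, proved in Appendix \ref{sec:app}.
\item Section \ref{sec:count} finds many choices for the next column in a regular slab.
\item Section \ref{sec:stat} shows that a typical choice gives a regular slab again.
\item Section \ref{sec:proof} carries out the induction.
\end{itemize}
\end{itemize}

\section{Conventions, a standing assumption and basic facts}\label{sec:conv}

We use the standard inner product and norm on $\R^{n}$, and $\Lambda^{*}$ denotes the dual of a lattice $\Lambda$. We put $e(t)\df e^{2\pi it}$ and $\hat{f}(y)\df\int f(x)e(-\ip{x}{y})\,dx$. Implied constants may always depend on $n$ and on the exponents $s,s',\eta$ that appear below.

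\subsection*{Standing Assumption}
\emph{The integers $m\geq1$ and $n\geq4m+1$ are fixed. The lattice $L\subseteq\R^{n}$ has covolume one and is irrational: there is no $t\neq0$ with $t\ip{x}{y}\in\Z$ for all $x,y\in L$.}

\subsection{Band limited functions}

A \emph{majorant} of a ball is a Schwartz function $g\geq0$ such that $g\geq1$ on that ball and $\hat{g}$ is supported in the unit ball. Every ball centred at $0$ has one: take a multiple of $|\hat{\chi}|^{2}$, where $\chi\geq0$ is a bump function with small support.

For each $\varepsilon>0$ there is also a real Schwartz function $\varphi$ on $\R$ such that
\begin{equation}\label{eq:minorant}
\varphi\leq1_{[-\varepsilon/2,\varepsilon/2]},\qquad\hat{\varphi}(0)>0,\qquad\hat{\varphi}\text{ has compact support}.
\end{equation}
One can take $\varphi(z)=(1-4z^{2}/\varepsilon^{2})g(Mz)/\max g$, with $g$ a majorant and $M$ large.

\subsection{Counting lattice points}

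Convex bodies are compact, symmetric about $0$, and have nonempty interior. The polar of $\cK$ is $\cK^{\circ}$. For a lattice $\Lambda\subseteq\R^{N}$ we put $[\cK]_{\Lambda}\df\#(\Lambda\cap\cK)$, and we drop the subscript when $\Lambda$ is understood. Let $\alpha_{i}(\Lambda)$ be the reciprocal of the least covolume of a rank $i$ subgroup of $\Lambda$. Put $\alpha_{0}\df1$ and $\alpha\df\max_{i}\alpha_{i}$.

\begin{lem}\label{lem:gon}
The following hold, with constants depending only on $N$.
\begin{enumerate}
\item $\#(\Lambda\cap(z+C\cK))\ll C^{N}[\cK]$ for all $z\in\R^{N}$ and $C\geq1$.
\item $[\cK][\cK']\ll[\cK\cap\cK'][\cK+\cK']$.
\item If $\Lambda$ has covolume one, then $[\cK]_{\Lambda}\asymp\vol(\cK)[\cK^{\circ}]_{\Lambda^{*}}$.
\item If $\cK$ is the unit ball, then $[\cK]_{\Lambda}\asymp\alpha(\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
These facts are standard. For (1), cover $z+C\cK$ by $O(C^{N})$ translates of $\frac{1}{2}\cK$ and take differences in each translate. For (2), the fibres of the addition map on $(\Lambda\cap\cK)\times(\Lambda\cap\cK')$ have at most $[2(\cK\cap\cK')]$ elements, and (1) applies.

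For (3), John's theorem and (1) reduce us to an ellipsoid $\cK=\{|Ax|\leq1\}$. Then $[\cK]\asymp\sum_{\lambda\in\Lambda}e^{-\pi|A\lambda|^{2}}$ by (1), and we apply Poisson summation. In (4), both sides are comparable to $\prod_{i}\max(1,\lambda_{i}^{-1})$, where the $\lambda_{i}$ are the successive minima.
\end{proof}

\section{The Davenport--Lewis problem in a Euclidean lattice}\label{sec:main}

\subsection{The main result}

We say that linearly independent vectors $z_{1},\dots,z_{m}\in\R^{n}$ form a \emph{reduced tuple} if their Gram matrix is reduced.

\begin{thm}\label{thm:main}
For every $\varepsilon>0$ there are $c=c(n,\varepsilon)>0$ and $C=C(L,\varepsilon)>0$ with the following property. Let $z_{1},\dots,z_{m}$ be a reduced tuple with Gram matrix $T$ and $|z_{1}|\geq C$, and let $\xi_{1},\dots,\xi_{m}\in\R^{n}$. Then there are at least $c(\det T)^{(n-m-1)/2}$ tuples $(x_{1},\dots,x_{m})$ with $x_{j}\in L+\xi_{j}$ and
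\[
|\ip{x_{i}}{x_{j}}-\ip{z_{i}}{z_{j}}|<\varepsilon,\qquad|x_{j}-z_{j}|<\varepsilon|z_{j}|\qquad(1\leq i,j\leq m).
\]
\end{thm}

\subsection{Proof of Theorems \ref{thm:intro} and \ref{thm:intro-cong}}

It suffices to prove Theorem \ref{thm:intro-cong}. After scaling $Q$, $T$ and $\varepsilon$ by a common factor, the irrational lattice $L=qQ^{1/2}\Z^{n}$ has covolume one. Let $\xi_{j}$ be the columns of $Q^{1/2}X_{0}$, and choose any tuple with Gram matrix $T$. Each tuple supplied by Theorem \ref{thm:main} consists of the columns of $Q^{1/2}X$, for a matrix $X$ counted in Theorem \ref{thm:intro-cong}.\qed

\section{Slabs and their resonances}\label{sec:slabs}

In this section we define the function that controls all our exponential sums, prove its basic properties, and formulate the induction hypothesis.

\subsection{The resonance function}

A \emph{$k$-frame} is a tuple $\w=(w_{1},\dots,w_{k})$ of nonzero, pairwise orthogonal vectors in $\R^{n}$, where $0\leq k\leq m-1$. The $w_{i}$ need not lie in $L$. Let $W$ be their orthogonal complement and put $d\df n-k\geq5$. We write $x'$ for the orthogonal projection of $x\in\R^{n}$ to $W$.

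For $P>0$, let $A=A_{\w,P}$ be the self-adjoint operator that equals $P^{-1}$ on $W$ and sends $w_{i}$ to $|w_{i}|w_{i}$. Thus
\[
|Ax|^{2}=\frac{|x'|^{2}}{P^{2}}+\sum_{i}\ip{x}{w_{i}}^{2},\qquad\Big|A^{-1}\Big(y'+\sum_{i}\sigma_{i}w_{i}\Big)\Big|^{2}=P^{2}|y'|^{2}+\sum_{i}\sigma_{i}^{2}.
\]
The \emph{slab} of radius $P$ is the ellipsoid $\cB\df\{|Ax|\leq1\}$. Its polar is $\cB^{\circ}=\{|A^{-1}y|\leq1\}$. We put
\[
v\df\det A^{-1}=\frac{P^{d}}{|w_{1}|\cdots|w_{k}|},\qquad\delta(\w,P)\df\min_{0\neq y\in L^{*}}|A^{-1}y|.
\]
As $P$ increases, $\delta(\w,P)$ does not decrease and $\delta(\w,P)/P$ does not increase.

\begin{defn}
For $t\in\R$ consider the lattice of covolume one
\[
\Lambda_{t}\df\{(h,\,th'-y)\mid h\in L,\ y\in L^{*}\}\subseteq\R^{n}\times\R^{n}.
\]
The \emph{resonance function} of the slab is
\[
\rho(t)=\rho_{\w,P}(t)\df v^{-1}[\cB\times\cB^{\circ}]_{\Lambda_{t}}.
\]
\end{defn}

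If $\delta(\w,P)\geq3$, then $h$ determines $y$ in this count. In that case
\[
\rho(t)=v^{-1}\#E_{t},\qquad\text{where }E_{t}\df\{h\in L\cap\cB\mid th'\in L^{*}+\cB^{\circ}\}.
\]
Note that $0\in E_{t}$. When the frame is fixed and the radius varies, we write $A_{P},\cB_{P},v_{P},\rho_{P}$.

Let $a(\tau)$ and $u(r)$ act on $W\times W$ by
\[
a(\tau)(p,q)=(\tau^{-1}p,\tau q),\qquad u(r)(p,q)=(p,q+rp),
\]
and trivially on its orthogonal complement in $\R^{n}\times\R^{n}$. Put $\Lambda_{P,t}\df(A_{P}\times A_{P}^{-1})\Lambda_{t}$. By Lemma \ref{lem:gon} and a direct computation,
\begin{equation}\label{eq:orbit}
v_{P}\rho_{P}(t)\asymp\alpha(\Lambda_{P,t}),\qquad\Lambda_{P,t}=a(P/R)\,u(R^{2}(t-t_{0}))\,\Lambda_{R,t_{0}}.
\end{equation}

\subsection{Basic properties}

Part (4) of the next lemma is a version of the multiplicative inequality of Bentkus and G\"otze \cite{BG}.

\begin{lem}\label{lem:basic}
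Fix a frame $\w$ and let $P\geq R>0$.
\begin{enumerate}
\item If $|t-t_{0}|\leq R^{-2}$, then $\rho_{P}(t)\ll\rho_{R}(t_{0})$.
\end{enumerate}
If $\delta(\w,R)\geq3$, then also:
\begin{enumerate}
\setcounter{enumi}{1}
\item $[\cB_{P}]_{L}\asymp v_{P}$, and hence $\rho_{P}\ll1$.
\item $\rho_{P}(t)\ll(P^{2}|t|)^{-d}+(R^{2}|t|)^{d}$ for $0<|t|\leq R^{-2}$.
\item $\rho_{P}(t_{1})\rho_{P}(t_{2})\ll\rho_{P}(t_{1}-t_{2})$ for all $t_{1},t_{2}\in\R$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\tau=P/R$ we have $\alpha(a(\tau)\Lambda)\leq\tau^{d}\alpha(\Lambda)$ and $v_{P}=\tau^{d}v_{R}$. So (1) follows from \eqref{eq:orbit}. Part (2) is Lemma \ref{lem:gon}(3).

For (3), suppose first that $|t|\leq(PR)^{-1}$. If $h\in\cB_{P}$, $y\in L^{*}$ and $th'-y\in\cB_{P}^{\circ}$, then $|A_{R}^{-1}y|\leq R|t|P+1\leq2$, so $y=0$. It follows that $|h'|\leq P_{1}\df(P|t|)^{-1}$, and therefore $E_{t}\subseteq2\cB_{P_{1}}$. Since $P_{1}\geq R$, part (2) gives
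\[
\rho_{P}(t)\ll v_{P_{1}}/v_{P}=(P^{2}|t|)^{-d}.
\]
If instead $(PR)^{-1}<|t|\leq R^{-2}$, put $P_{2}\df(R|t|)^{-1}\in[R,P]$. By (1) and the first case, $\rho_{P}(t)\ll\rho_{P_{2}}(t)\ll(R^{2}|t|)^{d}$.

For (4), consider the addition map $E_{t_{1}}\times E_{t_{2}}\to L\cap2\cB_{P}$. Its target has $O(v_{P})$ elements. Two pairs in the same fibre differ by $(h,-h)$, where $h\in L\cap2\cB_{P}$ and $(t_{1}-t_{2})h'\in L^{*}+4\cB_{P}^{\circ}$. By Lemma \ref{lem:gon}(1), each fibre has $O(v_{P}\rho_{P}(t_{1}-t_{2}))$ elements.
\end{proof}

\subsection{Regular sequences}

We now consider sequences $(\w_{\nu},P_{\nu})$, $\nu\in\N$, of $k$-frames and radii, with $k$ fixed and $P_{\nu}\to\infty$. We suppress the index $\nu$. Statements about a sequence are meant for all large $\nu$. For $s>0$ and $B,K\geq1$ put
\[
I_{s}(B,K)\df P^{2}\int_{B/P^{2}\leq|t|\leq K}\rho_{\w,P}(t)^{s}\,dt.
\]

\begin{defn}\label{def:regular}
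The sequence $(\w,P)$ is \emph{$s$-regular} if $\delta(\w,P)\to\infty$ and
\[
\lim_{B\to\infty}\limsup_{\nu\to\infty}I_{s}(B,K)=0\qquad\text{for every }K\geq1.
\]
\end{defn}

By Lemma \ref{lem:basic}(2), an $s$-regular sequence is $s'$-regular for every $s'>s$.

\begin{lem}\label{lem:criterion}
Suppose that $\delta(\w,P)\to\infty$, and consider the following conditions.
\begin{enumerate}
\item[(a)] $P^{2}\int_{-K}^{K}\rho(t)^{s}dt$ is bounded in $\nu$, for every $K$.
\item[(b)] $\rho(t)\to0$ along every subsequence on which $t=t_{\nu}$ is bounded and $P^{2}|t|\to\infty$.
\end{enumerate}
An $s$-regular sequence satisfies \textup{(a)} and \textup{(b)}. Conversely, \textup{(a)} and \textup{(b)} imply $s'$-regularity for every $s'>s$.
\end{lem}

\begin{proof}
Assume $s$-regularity. The range $|t|\leq B/P^{2}$ contributes $O(B)$ to the quantity in (a), so (a) holds. For $|t|\leq K$ with $P^{2}|t|\geq2$, Lemma \ref{lem:basic}(1) gives $\rho(t)^{s}\ll I_{s}(P^{2}|t|-1,K+1)$, which proves (b).

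Conversely, let $M(B)$ be the supremum of $\rho$ on $B/P^{2}\leq|t|\leq K$. Condition (b) gives $\lim_{B}\limsup_{\nu}M(B)=0$, and
\[
I_{s'}(B,K)\leq M(B)^{s'-s}P^{2}\int_{-K}^{K}\rho(t)^{s}dt.\qedhere
\]
\end{proof}

\section{Increasing the radius of a slab}\label{sec:scale}

Let $s\geq2/d$ and $\eta>0$. Combining \eqref{eq:orbit} with Proposition \ref{prop:margulis} of the appendix, we obtain for all $P\geq R>0$ and $t_{0}\in\R$ that
\begin{equation}\label{eq:margulis}
P^{2}\int_{|t-t_{0}|\leq R^{-2}}\rho_{P}(t)^{s}dt\ll(P/R)^{\eta}\rho_{R}(t_{0})^{s}.
\end{equation}
We have no control over $P/R$, so the factor $(P/R)^{\eta}$ has to be removed. This can be done at the cost of an arbitrarily small increase of $s$.

\subsection{A bound without loss}

\begin{lem}\label{lem:lossless}
Let $P\geq R\geq1$, $\delta(\w,R)\geq3$ and $2/d\leq s<s'$. Then for all $K\geq1$,
\[
P^{2}\int_{-K}^{K}\rho_{P}(t)^{s'}dt\ll J\df R^{2}\int_{-2K}^{2K}\rho_{R}(t)^{s}dt.
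\]
\end{lem}

\begin{proof}
Put $\eta\df(s'-s)/3$. Cover $[-K,K]$ by non-overlapping intervals of length $R^{-2}$ whose union $\Omega$ lies in $[-2K,2K]$. Averaging \eqref{eq:margulis} over $t_{0}$ in each interval and summing, we get
\begin{equation}\label{eq:summed}
P_{1}^{2}\int_{\Omega}\rho_{P_{1}}^{s}\ll(P_{1}/R)^{\eta}J\qquad\text{for all }P_{1}\geq R.
\end{equation}
Let $\Omega_{H}\df\{t\in\Omega\mid\rho_{P}(t)\geq1/H\}$. We claim that there is an integer $H_{0}$, depending only on $n$, such that
\begin{equation}\label{eq:level}
P^{2}\int_{\Omega_{H}}\rho_{P}^{s}\ll H^{2\eta}J\qquad\text{for all integers }H\geq H_{0}.
\end{equation}

If $P\leq H^{2}R$, this follows from \eqref{eq:summed}. Otherwise put $P_{1}\df HR$ and $P_{2}\df P/H>P_{1}$, and divide $\Omega$ into intervals $I$ of length $P_{1}^{-2}$. If $t_{0}$ and $t$ are distinct points of $\Omega_{H}\cap I$, then Lemma \ref{lem:basic}(3),(4) gives
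\[
H^{-2}\ll(P^{2}|t-t_{0}|)^{-d}+H^{-2d}.
\]
For large $H$ this forces $P^{2}|t-t_{0}|\ll H^{2/d}$, and hence $|t-t_{0}|\leq P_{2}^{-2}$. So, for $t_{0}\in\Omega_{H}\cap I$, the bound \eqref{eq:margulis} and Lemma \ref{lem:basic}(1) give
\[
P^{2}\int_{\Omega_{H}\cap I}\rho_{P}^{s}\ll H^{\eta}\rho_{P_{2}}(t_{0})^{s}\ll H^{\eta}P_{1}^{2}\int_{I}\rho_{P_{1}}^{s}.
\]
Summing over $I$ and using \eqref{eq:summed} proves \eqref{eq:level}.

On $\Omega_{H_{0}}$ we have $\rho_{P}^{s'}\ll\rho_{P}^{s}$. On $\Omega_{2H}\smallsetminus\Omega_{H}$ we have $\rho_{P}^{s'}\leq H^{-3\eta}\rho_{P}^{s}$. The lemma follows from \eqref{eq:level} by summing over $H=2^{j}H_{0}$, $j\geq0$.
\end{proof}

\subsection{Consequences for regular sequences}

\begin{prop}\label{prop:scale}
Let $(\w,R)$ be $s$-regular with $s\geq2/d$, and let $P$ be any sequence with $P\gg R$. Then $(\w,P)$ is $s'$-regular for every $s'>s$.
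\end{prop}

\begin{proof}
Multiplying $R$ by a fixed constant changes $\delta$ and $\rho$ by bounded factors. We may therefore assume $P\geq R$, and then $\delta(\w,P)\to\infty$. By Lemma \ref{lem:lossless}, condition (a) of Lemma \ref{lem:criterion} holds for $(\w,P)$ with every exponent greater than $s$.

To check (b), let $t$ be bounded with $P^{2}|t|\to\infty$. Passing to a further subsequence, we may assume that $R^{2}|t|$ either tends to infinity or is bounded. In the first case $\rho_{P}(t)\ll\rho_{R}(t)\to0$. In the second case put $R_{0}\df3R/\delta(\w,R)$. Then $\delta(\w,R_{0})\geq3$ and $R_{0}^{2}|t|\to0$, so $\rho_{P}(t)\to0$ by Lemma \ref{lem:basic}(3).
\end{proof}

The next proposition starts the induction. It is the only place where we use that $L$ is irrational.

\begin{prop}\label{prop:base}
If $\w$ is the empty frame and $P\to\infty$, then $(\w,P)$ is $s$-regular for every $s>2/n$.
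\end{prop}

\begin{proof}
Here $\cB_{P}$ is the ball of radius $P$, and $\delta(\w,P)\to\infty$. Fix $R\geq1$ with $\delta(\w,R)\geq3$. Lemma \ref{lem:lossless} gives condition (a) of Lemma \ref{lem:criterion} for every exponent greater than $2/n$.

To check (b), we may assume that $t$ converges to some $t_{\infty}$. If $t_{\infty}=0$, we apply Lemma \ref{lem:basic}(3). Suppose that $t_{\infty}\neq0$. For every fixed $R_{1}$, Lemma \ref{lem:basic}(1) gives $\limsup\rho_{P}(t)\ll\rho_{R_{1}}(t_{\infty})$.

By irrationality, the homomorphism $L\to\R^{n}/L^{*}$, $h\mapsto t_{\infty}h$, has infinite image. By Weyl's criterion, the images of the points of $L\cap\cB_{R_{1}}$ equidistribute in the closure of that image as $R_{1}\to\infty$. The Haar measure of an infinite compact group has no atoms. Hence the proportion of these points that land within $1/R_{1}$ of zero tends to $0$. This says that $\rho_{R_{1}}(t_{\infty})\to0$.
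\end{proof}

\section{Lattice points near a sphere in a slab}\label{sec:count}

\subsection{Exponential sums}

Let $f$ be a smooth, compactly supported, real function on $\R^{n}$, and let $x_{0},\xi\in\R^{n}$. For $t\in\R$ and $\zeta\in\R^{n}$ put
\[
F(x)\df f(A(x-x_{0})),\qquad\theta(t,\zeta)\df\frac{1}{v}\sum_{x\in L+\xi}F(x)\,e\left(\tfrac{t}{2}|x'|^{2}+\ip{\zeta}{x}\right).
\]

\begin{lem}\label{lem:weyl}
Suppose that $\delta(\w,P)\geq3$. For all $t,\sigma\in\R$ and $\zeta\in\R^{n}$,
\[
|\theta(t,\zeta)|^{2}\ll_{f}\rho(t),\qquad\sum_{h\in L\cap\cB}|\theta(t,\sigma h')|^{2}\ll_{f}v\rho(\sigma).
\]
\end{lem}

\begin{proof}
Choose $C\geq1$ at least the diameter of the support of $f$. Weyl differencing gives
\[
|\theta(t,\zeta)|^{2}\leq v^{-2}\sum_{h\in L\cap C\cB}\Big|\sum_{x\in L+\xi}F(x+h)F(x)e(\ip{th'}{x})\Big|.
\]
The functions $p\mapsto f(p+Ah)f(p)$ have uniformly bounded supports and derivatives. By Poisson summation, the inner sum is therefore $\ll v\sum_{y\in L^{*}}(1+|A^{-1}(th'-y)|)^{-2n-1}$. Hence
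\[
|\theta(t,\zeta)|^{2}\ll v^{-1}\sum_{\lambda\in\Lambda_{P,t}}(1+|\lambda|)^{-2n-1}\ll\rho(t),
\]
where the last step applies Lemma \ref{lem:gon}(1) to dyadic balls.

For the second bound, let $g$ be a majorant of the unit ball, and bound the sum by $\sum_{h\in L}g(Ah)|\theta(t,\sigma h')|^{2}$. Open the square. A pair $x_{1},x_{2}$ with difference $z\in L\cap C\cB$ contributes $O(v^{-2})$ times
\[
\sum_{h\in L}g(Ah)e(\ip{h}{\sigma z'})=v\sum_{y\in L^{*}}\hat{g}(A^{-1}(y-\sigma z')).
\]
Each $z$ comes from $O(v)$ pairs, by Lemmas \ref{lem:gon}(1) and \ref{lem:basic}(2). The total is thus $\ll[C\cB\times\cB^{\circ}]_{\Lambda_{\sigma}}\ll v\rho(\sigma)$.
\end{proof}

\begin{cor}\label{cor:mean}
Suppose that $\delta(\w,P)\geq3$ and $0<s\leq1/4$. For every nonempty $E\subseteq L\cap\cB$,
\[
\frac{1}{\#E}\sum_{h\in E}|\theta(t,\sigma h')|\ll_{f}\Big(\frac{v}{\#E}\Big)^{s}\rho(t)^{s}\rho(\sigma)^{s}.
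\]
\end{cor}

\begin{proof}
Call the left side $M$. Lemma \ref{lem:weyl} and the Cauchy--Schwarz inequality give $M\ll\rho(t)^{1/2}\ll1$ and $M\ll(v\rho(\sigma)/\#E)^{1/2}$. Now write $M=M^{2s}M^{2s}M^{1-4s}$.
\end{proof}

\subsection{The choices for the next vector}

Fix $\varepsilon\in(0,1/2)$. Along with $(\w,P)$, consider arbitrary sequences of vectors $\xi\in\R^{n}$, vectors $b\in W^{\perp}$, and unit vectors $\omega\in W$. Put $x_{0}\df b+P\omega$ and
\begin{equation}\label{eq:S}
\cS\df\left\{x\in L+\xi\ \middle|\ |A(x-x_{0})|\leq\varepsilon,\ \big||x'|^{2}-P^{2}\big|\leq\varepsilon\right\}.
\end{equation}
Every $x\in\cS$ satisfies $|x'/P-\omega|\leq\varepsilon$ and $|\ip{x-b}{w_{i}}|\leq\varepsilon$ for all $i$.

\begin{prop}\label{prop:count}
There is $c_{0}=c_{0}(n,\varepsilon)>0$ such that, if $(\w,P)$ is $\frac{1}{2}$-regular, then $\#\cS\geq c_{0}v/P^{2}$ for all large $\nu$.
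\end{prop}

\begin{proof}
Take $f$ radial and supported in the ball of radius $\varepsilon$, with $0\leq f\leq1=f(0)$. Let $\varphi$ be as in \eqref{eq:minorant}, with $\hat{\varphi}$ supported in $[-K,K]$. By Fourier inversion,
\begin{equation}\label{eq:circle}
\frac{P^{2}}{v}\#\cS\geq\frac{P^{2}}{v}\sum_{x\in L+\xi}F(x)\varphi\Big(\frac{|x'|^{2}-P^{2}}{2}\Big)=\int_{\R}\hat{\varphi}\Big(\frac{r}{P^{2}}\Big)\theta\Big(\frac{r}{P^{2}},0\Big)e\Big(-\frac{r}{2}\Big)dr.
\end{equation}
By Lemma \ref{lem:weyl}, the range $|r|\geq B$ contributes $O(I_{1/2}(B,K))$.

For $|r|\leq B$ we apply Poisson summation to $\theta$. The minimum of the lattice $A^{-1}L^{*}$ is $\delta(\w,P)$, which tends to infinity, so the nonzero frequencies contribute $o(1)$. Substituting $p=A(x-x_{0})$, we get uniformly in $|r|\leq B$ that
\[
\theta(r/P^{2},0)e(-r/2)=\int_{\R^{n}}f(p)\,e\Big(r\,\frac{|\omega+p'|^{2}-1}{2}\Big)dp+o(1)=\hat{D}(-r)+o(1).
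\]
Here $D$ is the density of the image of $f(p)dp$ under $p\mapsto(|\omega+p'|^{2}-1)/2$. This map is a submersion on the support of $f$, so $D$ is smooth and compactly supported, and $D(0)>0$. Since $f$ is radial, $D$ depends only on $f$ and $k$.

Letting first $\nu$ and then $B$ tend to infinity, we see that the right side of \eqref{eq:circle} converges to $\hat{\varphi}(0)D(0)>0$.
\end{proof}

\section{Statistics of the new slab}\label{sec:stat}

Assume now that $k\leq m-2$. Each $x\in\cS$ gives a $(k+1)$-frame $\w^{+}\df(\w,x')$. A superscript $+$ marks the objects attached to $(\w^{+},P)$. This section proves the inductive step.

\begin{prop}\label{prop:step}
Let $(\w,P)$ be $s$-regular with $s\leq1/4$, and define $\kappa$ by $1/\kappa=1/s-2$. Let $\cS'\subseteq\cS$ be subsets with $\#\cS'\geq\frac{1}{2}\#\cS$. Then one can choose $x\in\cS'$, for each large $\nu$, so that $(\w^{+},P)$ is $\kappa$-regular.
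\end{prop}

The proof has two parts.
\begin{itemize}
\item Section \ref{subsec:duality} bounds $\rho^{+}(t)$ in terms of the proportion of $E_{t}$ that is almost orthogonal to $x'$.
\item Section \ref{subsec:average} averages this proportion over $\cS$. Corollary \ref{cor:mean} controls the average by the resonance function of the old slab.
\end{itemize}

\subsection{A duality inequality}\label{subsec:duality}

\begin{lem}\label{lem:duality}
Let $P\geq2$ and $\delta(\w,P)\geq3$. Let $w\in W$ satisfy $P/2\leq|w|\leq2P$, let $\w^{+}=(\w,w)$, and put
\[
\beta(t,w)\df P^{2}\,\frac{\#\{h\in E_{t}\mid|\ip{h}{w}|\leq1\}}{\#E_{t}}.
\]
Then $\rho^{+}(t)\ll_{K}\rho(t)\beta(t,w)^{2}$ for $|t|\leq K$.
\end{lem}

\begin{proof}
Let $\cC\df\{h\in\cB\mid|\ip{h}{w}|\leq1\}$. Its polar $\cC^{\circ}$ is the convex hull of $\cB^{\circ}$ and $\pm w$. Since $P|w|\geq1$, we have $\cB^{+}\subseteq\cC\subseteq2\cB^{+}$. Therefore $(\cB^{+})^{\circ}\subseteq2\cC^{\circ}$ and $\vol(\cC)\asymp v^{+}\asymp v/P^{2}$. All brackets below refer to the lattice $\Lambda_{t}$ of the old frame $\w$.

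The projection of $h$ to $W^{+}$ is $h'-\ip{h}{w}w/|w|^{2}$. For $h\in\cC$ it differs from $h'$ by an element of $\cC^{\circ}$. Hence
\begin{equation}\label{eq:dual1}
v^{+}\rho^{+}(t)\leq[\cC\times(K+2)\cC^{\circ}]\ll_{K}[\cC\times\cC^{\circ}].
\end{equation}
As $\cC\subseteq\cB$ and $\cB^{\circ}\subseteq\cC^{\circ}$, Lemma \ref{lem:gon}(1),(2) gives
\begin{equation}\label{eq:dual2}
[\cB\times\cB^{\circ}]\,[\cC\times\cC^{\circ}]\ll[\cC\times\cB^{\circ}]\,[\cB\times\cC^{\circ}].
\end{equation}

Let $\iota(p,q)\df(q,-p)$. Since $h\mapsto h'$ is self-adjoint, $\iota\Lambda_{t}$ pairs integrally with $\Lambda_{t}$. Both lattices have covolume one, so $\iota\Lambda_{t}=\Lambda_{t}^{*}$. The polar of $\cC\times\cB^{\circ}$ lies between $\frac{1}{2}\iota(\cB\times\cC^{\circ})$ and $\iota(\cB\times\cC^{\circ})$, and $\vol(\cC\times\cB^{\circ})\asymp P^{-2}$. By Lemma \ref{lem:gon}(1),(3),
\begin{equation}\label{eq:dual3}
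[\cB\times\cC^{\circ}]\asymp P^{2}[\cC\times\cB^{\circ}].
\end{equation}
By definition, $[\cB\times\cB^{\circ}]=v\rho(t)$ and $[\cC\times\cB^{\circ}]=v\rho(t)\beta(t,w)/P^{2}$. So \eqref{eq:dual2} and \eqref{eq:dual3} give $[\cC\times\cC^{\circ}]\ll vP^{-2}\rho(t)\beta(t,w)^{2}$. We conclude by \eqref{eq:dual1}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}\label{subsec:average}

Probabilities and expectations refer to a uniformly chosen $x\in\cS$. Implied constants may now depend on $\varepsilon$ and on the given sequence, but not on $\nu$, $t$, $\sigma$ or $B$.

Take $f\geq0$ with $f\geq1$ on the unit ball, let $\psi$ be a majorant of $[-1,1]$, and let $\mu$ be the measure on $L+\xi$ that gives $x$ the mass
\[
\frac{P^{2}}{v}F(x)\,\psi\Big(\frac{|x'|^{2}-P^{2}}{2}\Big).
\]
By Proposition \ref{prop:count}, $\E\Phi\ll\int\Phi\,d\mu$ for every function $\Phi\geq0$. Fourier inversion gives
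\[
\Big|\int e(\ip{\zeta}{x})d\mu(x)\Big|\ll P^{2}\int_{-1}^{1}|\theta(t,\zeta)|dt.
\]
We apply Corollary \ref{cor:mean} and condition (a) of Lemma \ref{lem:criterion}. For every $\sigma\in\R$ and every nonempty $E\subseteq L\cap\cB$, this yields
\begin{equation}\label{eq:key}
\frac{1}{\#E}\sum_{h\in E}\Big|\int e(\sigma\ip{h}{x'})d\mu(x)\Big|\ll\Big(\frac{v}{\#E}\Big)^{s}\rho(\sigma)^{s}.
\end{equation}

\subsubsection{First step: the resonance function}

Bounding $1_{[-1,1]}$ by $\psi$ and applying \eqref{eq:key} with $E=E_{t}$, we obtain
\[
\E\beta(t,x')\ll\frac{P^{2}}{\#E_{t}}\sum_{h\in E_{t}}\int\psi(\ip{h}{x'})d\mu(x)\ll\rho(t)^{-s}P^{2}\int_{-1}^{1}\rho(\sigma)^{s}d\sigma\ll\rho(t)^{-s}.
\]
We have $2\kappa\leq1$ and $\kappa(1-2s)=s$. For $|t|\leq K$, Lemma \ref{lem:duality} and Jensen's inequality therefore give
\[
\E\big(\rho^{+}(t)^{\kappa}\big)\ll_{K}\rho(t)^{\kappa}\big(\E\beta(t,x')\big)^{2\kappa}\ll\rho(t)^{s}.
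\]
Integrating over $t$, we conclude that
\begin{equation}\label{eq:Iplus}
\E I_{\kappa}^{+}(B,K)\ll_{K}I_{s}(B,K).
\end{equation}

\subsubsection{Second step: short dual vectors}

We claim that for every fixed $C\geq1$,
\begin{equation}\label{eq:deltaplus}
\mathbb{P}\big(\delta(\w^{+},P)\leq C\big)\to0.
\end{equation}
Write $\delta=\delta(\w,P)$ and suppose that $\delta(\w^{+},P)\leq C$. Then there are $0\neq y\in L^{*}$ and $\sigma_{0}\in[-C,C]$ with $y\in\sigma_{0}x'+C\cB^{\circ}$. Since $|x'|\leq2P$, we have
\[
\delta\leq|A^{-1}y|\leq C+2P^{2}|\sigma_{0}|.
\]
Recall that $\delta\to\infty$. So, for large $\nu$, every $\sigma$ within $P^{-2}$ of $\sigma_{0}$ satisfies
\[
\frac{\delta}{4P^{2}}\leq|\sigma|\leq C+1,\qquad|A^{-1}(\sigma x'-y)|\leq C+2.
\]

Let $g$ be a majorant of the ball of radius $C+2$, and put
\[
\Phi_{\sigma}(x)\df\sum_{y\in L^{*}}g(A^{-1}(\sigma x'-y))=\frac{1}{v}\sum_{h\in L\cap\cB}\hat{g}(Ah)\,e(\sigma\ip{h}{x'}).
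\]
The equality is Poisson summation. By \eqref{eq:key} with $E=L\cap\cB$, we have $\E\Phi_{\sigma}\ll_{C}\rho(\sigma)^{s}$. Hence
\[
\mathbb{P}\big(\delta(\w^{+},P)\leq C\big)\leq P^{2}\int_{\delta/(4P^{2})\leq|\sigma|\leq C+1}\E\Phi_{\sigma}\,d\sigma\ll_{C}I_{s}(\delta/4,C+1).
\]
The right side tends to zero by $s$-regularity, which proves \eqref{eq:deltaplus}.

\subsubsection{Third step: choosing $x$}

Let $j\in\N$. By \eqref{eq:Iplus}, \eqref{eq:deltaplus} and Markov's inequality, there are $B_{j}\geq1$ and $\nu_{j}\geq j$ such that the event
\[
\delta(\w^{+},P)\leq j\quad\text{or}\quad I_{\kappa}^{+}(B_{j},j)\geq1/j
\]
has probability less than $2^{-j-1}$ for all $\nu\geq\nu_{j}$. For a given $\nu$, the events with $\nu_{j}\leq\nu$ have total probability less than $1/2$. We choose $x\in\cS'$ outside all of them.

With this choice $\delta(\w^{+},P)\to\infty$. Moreover, $\limsup_{\nu}I_{\kappa}^{+}(B,K)\leq1/j$ whenever $K\leq j$ and $B\geq B_{j}$. Thus $(\w^{+},P)$ is $\kappa$-regular.\qed

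\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We may assume that $\varepsilon$ is small, and it is enough to obtain the inequalities of the theorem with $O(\varepsilon)$ in place of $\varepsilon$. Consider an arbitrary sequence of data $(z_{j},\xi_{j})_{j\leq m}$ with $|z_{1}|\to\infty$. It suffices to prove the lower bound for all large terms of this sequence, with a constant depending only on $n$ and $\varepsilon$.

Let $z_{1}^{*},\dots,z_{m}^{*}$ be the Gram--Schmidt orthogonalization of the tuple, and write
\[
z_{j}=\sum_{i\leq j}\gamma_{ij}z_{i}^{*},\qquad\gamma_{jj}=1,\qquad P_{j}\df|z_{j}^{*}|.
\]
Reduced matrices lie in a fixed Siegel domain (see \cite[Chapter 12]{Ca}). This means that $\gamma_{ij}=O(1)$ and $P_{j}\ll P_{j+1}$. In particular $P_{j}\asymp|z_{j}|$, and all $P_{j}$ tend to infinity. Also $\det T=(P_{1}\cdots P_{m})^{2}$.

\subsection{Admissible tuples}

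We define \emph{admissible} tuples recursively, starting from the empty tuple. Suppose that $(x_{1},\dots,x_{j-1})$ is admissible, and let $\w_{j-1}=(w_{1},\dots,w_{j-1})$ be its Gram--Schmidt orthogonalization. Let $\cS_{j}$ be the set \eqref{eq:S} for the frame $\w_{j-1}$ and the data
\[
P=P_{j},\qquad\xi=\xi_{j},\qquad b=\sum_{i<j}\gamma_{ij}w_{i},\qquad\omega=\frac{(z_{j}^{*})'}{|(z_{j}^{*})'|}.
\]
The tuple $(x_{1},\dots,x_{j})$ is admissible if $x_{j}\in\cS_{j}$. In that case $w_{j}=x_{j}'$.

We check by induction that $\omega$ is well defined and that
\begin{equation}\label{eq:direction}
|w_{j}-z_{j}^{*}|\ll\varepsilon P_{j}.
\end{equation}
Assume \eqref{eq:direction} for all $i<j$. Since $z_{j}^{*}$ is orthogonal to each $z_{i}^{*}$ with $i<j$, we get $|(z_{j}^{*})'-z_{j}^{*}|\ll\varepsilon P_{j}$. So $\omega$ is defined and lies within $O(\varepsilon)$ of $z_{j}^{*}/P_{j}$. As $|w_{j}/P_{j}-\omega|\leq\varepsilon$, this proves \eqref{eq:direction} for $j$.

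Now let $(x_{1},\dots,x_{m})$ be admissible, and write $x_{j}=\sum_{i\leq j}\tilde{\gamma}_{ij}w_{i}$. By \eqref{eq:S},
\[
|\tilde{\gamma}_{ij}-\gamma_{ij}|\,|w_{i}|^{2}\leq\varepsilon,\qquad\big||w_{i}|^{2}-P_{i}^{2}\big|\leq\varepsilon.
\]
For $j\leq l$ it follows that
\[
\ip{x_{j}}{x_{l}}=\sum_{i\leq j}\tilde{\gamma}_{ij}\tilde{\gamma}_{il}|w_{i}|^{2}=\sum_{i\leq j}\gamma_{ij}\gamma_{il}P_{i}^{2}+O(\varepsilon)=\ip{z_{j}}{z_{l}}+O(\varepsilon).
\]
By \eqref{eq:direction} we also have $|x_{j}-z_{j}|\ll\varepsilon|z_{j}|$. So every admissible $m$-tuple satisfies the required inequalities, and it remains to count them.

\subsection{Counting admissible tuples}

Define $s_{1},\dots,s_{m}$ by
\[
\frac{1}{s_{j}}\df\frac{n}{2}-2(j-1)-\frac{j}{2m},
\]
and for $j<m$ put $1/\kappa_{j}\df1/s_{j}-2$. Since $n\geq4m+1$, we have $s_{1}>2/n$ and $s_{m}\leq1/2$. For $j<m$ we have
\[
s_{j}\leq\frac{1}{4},\qquad\frac{2}{n-j}\leq\kappa_{j}<s_{j+1}.
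\]

Let $\cN(x_{1},\dots,x_{j})$ be the number of admissible $m$-tuples that begin with $x_{1},\dots,x_{j}$. We choose $x_{1},\dots,x_{m-1}$ successively, so that $(\w_{j-1},P_{j})$ is $s_{j}$-regular for every $j\leq m$. For $j=1$ this regularity is Proposition \ref{prop:base}.

Suppose that $x_{1},\dots,x_{j-1}$ have been chosen, where $j<m$. Let $\cS_{j}'$ consist of $\lceil\#\cS_{j}/2\rceil$ elements $x\in\cS_{j}$ with the smallest values of $\cN(x_{1},\dots,x_{j-1},x)$. By Proposition \ref{prop:step}, we can choose $x_{j}\in\cS_{j}'$ so that $(\w_{j},P_{j})$ is $\kappa_{j}$-regular. By Proposition \ref{prop:scale}, $(\w_{j},P_{j+1})$ is then $s_{j+1}$-regular. The definition of $\cS_{j}'$ ensures that
\[
\cN(x_{1},\dots,x_{j-1})\geq\tfrac{1}{2}\,\#\cS_{j}\cdot\cN(x_{1},\dots,x_{j}).
\]

At the last step, $\cN(x_{1},\dots,x_{m-1})=\#\cS_{m}$. Since all $s_{j}\leq1/2$, Proposition \ref{prop:count} applies to every $\cS_{j}$. For large $\nu$, the number of admissible $m$-tuples is therefore at least
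\[
2^{1-m}\prod_{j=1}^{m}\#\cS_{j}\gg_{\varepsilon}\prod_{j=1}^{m}\frac{P_{j}^{\,n-j-1}}{P_{1}\cdots P_{j-1}}=\prod_{j=1}^{m}P_{j}^{\,n-m-1}=(\det T)^{(n-m-1)/2}.
\]
This proves Theorem \ref{thm:main}.\qed

\appendix

\section{Averages of the function \texorpdfstring{$\alpha$}{alpha}}\label{sec:app}

The argument below is that of Eskin, Margulis and Mozes \cite[Section 5]{EMM}. Its use for theta sums, with exponents for which the averages grow, comes from \cite{BGHM}. We include a proof because our representation of $\mathrm{SL}_{2}(\R)$ also has trivial summands.

\begin{prop}\label{prop:margulis}
Let $a(\tau)$ and $u(r)$ be as in Section \ref{sec:slabs}, and let $s\geq2/d$ and $\eta>0$. For every lattice $\Lambda\subseteq\R^{2n}$ of covolume one and every $\tau\geq1$,
\[
\int_{-1}^{1}\alpha(a(\tau)u(r)\Lambda)^{s}dr\ll\tau^{sd-2+\eta}\alpha(\Lambda)^{s}.
\]
\end{prop}

The actions attached to different $k$-frames are conjugate by orthogonal maps, so the constants will not depend on the frame. We first treat a single vector.

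\begin{lem}\label{lem:linear}
For $s\geq2/d$, $\tau\geq1$ and $0\neq\mathbf{v}\in\bigwedge^{i}\R^{2n}$,
\[
\int_{-1}^{1}|a(\tau)u(r)\mathbf{v}|^{-s}dr\ll\tau^{sd-2}|\mathbf{v}|^{-s}.
\]
\end{lem}

\begin{proof}
The space $\R^{2n}$ is the sum of $d$ copies of the standard representation of $\mathrm{SL}_{2}(\R)$ and a trivial representation. Its exterior powers are therefore sums of representations $\mathrm{Sym}^{j}\R^{2}$ with $j\leq d$. Keeping only the largest component of $\mathbf{v}$, we may assume that $\mathbf{v}\in\mathrm{Sym}^{j}\R^{2}$. The case $j=0$ is clear, since $sd\geq2$.

For $j\geq1$, scale $\mathbf{v}$ and factor it as $\ell_{1}\cdots\ell_{j}$ with unit vectors $\ell_{1},\dots,\ell_{j}\in\mathbb{C}^{2}$. By compactness, the norm of a product of $j$ vectors is comparable to the product of their norms. For $g=a(\tau)u(r)$ this gives
\[
|g\mathbf{v}|^{-s}\ll\sum_{l}|g\ell_{l}|^{-sj}\leq\sum_{l}\big(1+|g\ell_{l}|^{-sd}\big).
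\]
For a unit vector $\ell=(p,q)$ we have $|g\ell|\gg|p|/\tau+\tau|q+rp|$. If $|p|\leq1/2$, this is $\gg1$ for $|r|\leq1$. Otherwise it is $\gg\tau^{-1}+\tau|r-r_{0}|$, with $r_{0}=-\mathrm{Re}(q/p)$. In both cases $\int_{-1}^{1}|g\ell|^{-sd}dr\ll\tau^{sd-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:margulis}]
For $\tau_{0}\geq2$ define $\mathcal{A}\phi(\Lambda)\df\frac{1}{2}\int_{-1}^{1}\phi(a(\tau_{0})u(r)\Lambda)dr$. Let $M\geq1$ bound the norms of the maps $g=a(\tau_{0})u(r)$, $|r|\leq1$, and of their inverses, on all exterior powers.

Let $0<i<2n$, and let $\Delta$ be a rank $i$ subgroup of $\Lambda$ of least covolume. If every other primitive subgroup of rank $i$ has covolume at least $M^{2}\covol(\Delta)$, then $\alpha_{i}(g\Lambda)=1/\covol(g\Delta)$ for all these $g$, and Lemma \ref{lem:linear} applies. Otherwise there is another primitive subgroup $\Delta'$ of rank $i$ with $\covol(\Delta')<M^{2}\covol(\Delta)$. We then use the standard inequality
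\[
\covol(\Delta\cap\Delta')\covol(\Delta+\Delta')\leq\covol(\Delta)\covol(\Delta')
\]
(see \cite[Lemma 5.6]{EMM}). It gives $\alpha_{i}(g\Lambda)\leq M^{2}(\alpha_{i-j}(\Lambda)\alpha_{i+j}(\Lambda))^{1/2}$ for some $j\geq1$. In either case,
\[
\mathcal{A}\alpha_{i}^{s}\leq C_{0}\tau_{0}^{sd-2}\alpha_{i}^{s}+M^{2s}\max_{1\leq j\leq\min(i,2n-i)}(\alpha_{i-j}\alpha_{i+j})^{s/2},
\]
where $C_{0}\geq1$ does not depend on $\tau_{0}$. The functions $\alpha_{0}$ and $\alpha_{2n}$ are constant.

Fix $\tau_{0}$ with $\tau_{0}^{\eta}\geq2C_{0}$. For $0<\lambda<1$ put $\phi\df\sum_{i=0}^{2n}\lambda^{i(2n-i)}\alpha_{i}^{s}$. Then
\[
\lambda^{i(2n-i)}(\alpha_{i-j}\alpha_{i+j})^{s/2}\leq\lambda^{j^{2}}\phi\leq\lambda\phi.
\]
So we can fix $\lambda$ small enough that $\mathcal{A}\phi\leq\tau_{0}^{sd-2+\eta}\phi$. With $\lambda$ fixed, $\phi\asymp\alpha^{s}$.

Finally, $\mathcal{A}^{l}\phi(\Lambda)$ is the mean of $\phi(a(\tau_{0}^{l})u(r)\Lambda)$, where $r=\sum_{j=1}^{l}\tau_{0}^{2-2j}r_{j}$ and the $r_{j}$ are independent and uniform in $[-1,1]$. The density of $r$ equals $1/2$ on $[-1/2,1/2]$. Hence
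\[
\int_{-1/2}^{1/2}\alpha(a(\tau_{0}^{l})u(r)\Lambda)^{s}dr\ll\tau_{0}^{l(sd-2+\eta)}\alpha(\Lambda)^{s}\qquad(l\geq1).
\]
We apply this to the two lattices $u(\pm1/2)\Lambda$, with $l$ chosen so that $\tau_{0}^{l-1}\leq\tau<\tau_{0}^{l}$.
\end{proof}

\end{document}
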